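\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\kk}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\ext}{\op{ext}}
\newcommand{\E}{\op{E}}
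\newcommand{\Gr}{\op{Gr}}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\ts}{\mathsf t}

\title{Torsion Transformations of Cluster Characters and Generic Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We transport cluster characters across torsion pairs by means of a
multiplication formula. We deduce that the generic characters of every
Jacobi-finite quiver with potential span its Caldero--Chapoton algebra,
for all geometric coefficients. They form a basis when the extended
exchange matrix has full rank, and in any rank when the projectives have
$F$-polynomials with nonnegative coefficients. This proves the generic
basis conjecture in these cases without a reddening sequence. The main
step is a saturation theorem: over any Jacobian algebra, the tropical
$F$-polynomial of a $\tau$-rigid module gives the dimensions of its Hom
spaces from general presentations.
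\end{abstract}
\maketitle

\section*{Introduction}

We study the linear span of the \emph{cluster characters} of a quiver
with potential. Let $J$ be the completed Jacobian algebra and $B$ the
exchange matrix. A projective presentation $d$ of weight $\delta$, with
cokernel $M$, has the character
\[ \CC(d)=\sum_e\chi(\Gr^eM)\,x^{-\delta-eB}t^e, \]
where $\Gr^eM$ parametrizes quotients of dimension vector $e$ and the
$t_i$ are principal coefficients. The characters span the
\emph{Caldero--Chapoton algebra}. A general presentation of weight $g$
gives the \emph{generic character} $X_g$, and we write $\dv(g)$ for the
dimension vector of its cokernel. For finite-dimensional $J$,
Theorem~\ref{thm:basis} expands every character as a finite sum
\[ \CC(d)=X_\delta+\sum_{e\ne0}c_e\,t^eX_{\delta+eB},\qquad
c_e\in\ZZ,\qquad e+\dv(\delta+eB)\leq\dv M. \]
Hence the $X_g$ are a basis of this algebra over $\ZZ[t]$. The quiver
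need not have a reddening sequence. It may have loops and two-cycles, and
the potential may be degenerate.

Our starting point is the uniqueness principle of Fei
\cite[Lemmas~1.3 and 1.4]{Fei26}. A function satisfying the
multiplication formula is determined by its initial values, by a descent
which involves no mutation. Fei uses this to show that one substitution
carries every character to that of the suspended object. In
Theorem~\ref{thm:transport}, we apply the same principle to attach a
substitution to the \emph{torsion pair} of every stability weight. These
substitutions replace the missing mutation sequences. The formula we use
is one-sided, like the refined formula of Keller--Plamondon--Qin
\cite{KPQ}.

The substitutions themselves are the wall-crossing automorphisms which
are usually constructed with Hall algebras \cite{JS12,Nag13,Bri17}. The
framed quivers we use occur in the work of C\'ordova--Neitzke \cite{CN14}.

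\subsection*{Generic bases}
Geiss--Leclerc--Schr\"oer constructed generic bases for unipotent cells
and asked for the same description in general \cite{GLS12}. Plamondon
showed that, for the Markov quiver, generic characters need not lie in the
cluster algebra \cite[Example~4.3]{Pla13}. Cerulli
Irelli--Labardini-Fragoso--Schr\"oer then formulated the \emph{generic
basis conjecture} for the Caldero--Chapoton algebra
\cite[Conjecture~1.1]{CLS15}; see \cite{GLaS} for the version with
coefficients. Linear independence is known when $\ker B$ contains no
nonzero nonnegative vector \cite{CLS15,GLaS}, and the main difficulty is
spanning. Qin proved the basis property for injective-reachable seeds of
full rank, by following pointed expansions along a reddening sequence
\cite{Qin24}.

We prove spanning for every Jacobi-finite potential and all geometric
coefficients. Corollary~\ref{cor:coefficients} gives the basis property
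if the extended exchange matrix has no nonzero nonnegative kernel vector,
or if the projectives have $F$-polynomials with nonnegative coefficients.
We do not prove linear independence when both conditions fail. The
conjecture of \cite{CLS15} is also stated for infinite-dimensional and
non-Jacobian algebras, and we make no claim about bases there.

\subsection*{Saturation at rigid modules}
The \emph{tropical $F$-polynomial} of a module $R$ is
$f_R(g)=\max_{U\subseteq R}g(\dv U)$. Extending Schofield's formula
\cite{Sch92}, Fei proved that $\hom(kg,R)=f_R(kg)$ for some $k\geq1$, and
that $k=1$ suffices for reachable modules over Jacobian algebras
\cite[Section~3]{Fei23}. Theorem~\ref{thm:saturation} proves
\[ \hom(g,R)=f_R(g) \]
for every finite-dimensional $\tau$-rigid module over every Jacobian
algebra. The basis theorem needs only the injective modules, but our
induction passes through Jacobi-infinite potentials.

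The proof compares generic characters with theta functions. For the
latter we adapt the broken-line estimates of
Gross--Hacking--Keel--Kontsevich \cite{GHKK18}. For the former we adapt
the incidence varieties and Chern class counts of Crawley-Boevey
\cite{CB96a,CB96b}.

\subsection*{Organization}
We construct the substitutions in Section~\ref{sec:transport} and bound
the supports of transformed characters in Section~\ref{sec:bounds}.
Section~\ref{sec:general} concerns extremal quotients of general
presentations. Saturation is proved in Section~\ref{sec:saturation}, and
the basis theorem in Section~\ref{sec:basis}.

\section{Torsion pairs and cluster characters}\label{sec:transport}

The ground field is $\kk$, and $D$ denotes linear duality. Let $Q$ be a
finite quiver with vertices $1,\ldots,n$, and let $W$ be a formal linear
combination of cycles of length at least two. Until
Section~\ref{sec:basis}, the completed Jacobian algebra $J$ may be
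infinite-dimensional. Let $\A$ be the category of finite-dimensional
right $J$-modules, viewed as nilpotent representations of $Q$. Vectors
are rows, and
\[ b_{ij}=\#\{i\to j\}-\#\{j\to i\},\qquad
\langle e,e'\rangle=\sum_{i,j}e_ib_{ij}e'_j,\qquad |e|=\sum_ie_i. \]
We evaluate weights and $\langle-,-\rangle$ on modules through their
dimension vectors.

We use the following facts about the complete Ginzburg algebra $\Gamma$
\cite[Section~2 and Appendix]{KY11}. It is concentrated in nonpositive
degrees, with $H^0\Gamma=J$. The category $\A$ is the heart of the
finite-dimensional derived category, whose objects $X$ are perfect. For
perfect $L$, there are natural isomorphisms
$D\Hom^j(X,L)\simeq\Hom^{3-j}(L,X)$. In particular,
\begin{equation}\label{eq:euler}
\langle X,Y\rangle=\ext^1(X,Y)-\ext^1(Y,X)-\hom(X,Y)+\hom(Y,X)
\qquad(X,Y\in\A).
\end{equation}

A \emph{presentation} $d:P(\beta_1)\to P(\beta_0)$ has \emph{weight}
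$\delta=\beta_0-\beta_1$ and a possibly infinite-dimensional cokernel
$M$. The map $\Hom(d,X)$ has kernel $\Hom(M,X)$, and we denote its
cokernel by $\E(d,X)$. In $\mathbb L=\kk[x^{\pm1}][[t]]$, put
\[ y^e=x^{-eB}t^e,\qquad \CC(d)=x^{-\delta}\sum_e\chi(\Gr^eM)y^e. \]
We give $\mathbb L$ the Poisson bracket
\[ \{x^{-\delta}y^e,x^{-\delta'}y^{e'}\}=
\bigl(\delta(e')-\delta'(e)+\langle e,e'\rangle\bigr)
x^{-\delta-\delta'}y^{e+e'}. \]

A weight $\theta\in\RR^n$ defines two torsion pairs $\theta^+$ and
$\theta^-$ in $\A$. Their torsion classes consist of the modules all of
whose nonzero quotients satisfy $\theta\geq0$ and $\theta>0$,
respectively. A \emph{torsion pair} $\ts=(\T,\F)$ always means one of
these, and $\ts X$ is the torsion submodule of $X$.

A \emph{framing} is a quiver with potential whose restriction to a full
subquiver is $(Q,W)$. Its weight is $\delta_i=\sum_kb_{ki}$, summed over
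the new vertices $k$. A \emph{framed module} $N$ is a finite-dimensional
module over its Jacobian algebra with $N_k=\kk$ at every new vertex.
Isomorphisms are required to be the identity at these vertices, and
$\dv N$ records only the old ones. Let $N'$ be the submodule generated by
the $N_k$, and $N''$ the largest submodule of $N'$ in $\A$. We call
$N'/N''$ the \emph{core} of $N$.

We say that $N$ is \emph{$\ts$-stable} if its submodules in $\A$ lie in
$\F$ and its quotients in $\A$ lie in $\T$. A map between stable modules
with image in $\A$ is zero. Thus stable framed modules have no nontrivial
automorphisms. For a core $C$, we set
\[ \CC_\ts(C)=x^{-\delta}\sum_e
\chi\{N\text{ $\ts$-stable with core }C,\ \dv N=e\}\,y^e. \]
Here $\chi$ is the Euler characteristic of the set of isomorphism
classes, computed by stratifying it into geometric quotients. We write
$\CC(C)$ when $\T=0$.

We need two kinds of framing. Let $C_i$ be the simple module at a new
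sink, attached by one arrow from $i$. Then $\CC(C_i)=x_i$. For a
presentation $d=(d_{sr})$, add a vertex $0$, arrows $a_s$ from $0$ indexed
by the summands of $P(\beta_0)$, and arrows $b_r$ to $0$ indexed by those
of $P(\beta_1)$. Lift $d$ to the completed path algebra and use the
potential $W+\sum a_sd_{sr}b_r$. The relations $\sum_sa_sd_{sr}=0$ give
\[ \Ext^1(S_0,X)=\Hom(M,X)\quad(X\in\A),\qquad \CC(S_0)=\CC(d). \]

\begin{theorem}[Transport across a torsion pair]\label{thm:transport}
The assignments $x_i\mapsto\CC_\ts(C_i)$ and $t_i\mapsto t_i$ define a
continuous Poisson automorphism $\phi_\ts$ of $\mathbb L$. For every
framing and every core $C$,
\[ \phi_\ts\bigl(\CC(C)\bigr)=\CC_\ts(C). \]
\end{theorem}

\subsection{The multiplication formula and uniqueness}
Enlarge a framing by one more sink attached to $i$. Its framed modules
are the pairs $(N,\ell)$ with $\ell\in DN_i$. Let $\mathcal C_i(C)$ be the
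set of cores $(N,\ell)$ such that $N$ has core $C$ and $N\ne C$, modulo
rescaling of $\ell$. This set does not depend on $\ts$.

\begin{lemma}\label{lem:multiplication}
For every core $C$, with $c=\dv C$,
\[ \{\CC_\ts(C),\CC_\ts(C_i)\}=c_i\,\CC_\ts(C)\CC_\ts(C_i)
+\int_{\mathcal C_i(C)}\CC_\ts(C')\,d\chi. \]
\end{lemma}

\begin{proof}
We count in each dimension vector, where all sets and maps below are
constructible. Let $\X$ consist of the stable $(N,\ell)$ for which $N$ has
core $C$. Let $\X_0\subseteq\X$ be given by $\ell|_{N'}=0$.

Let $V$ be the line at the sink or, on $\X_0$, the submodule $N'$. Enlarge
$V$ by the largest submodule of $(N,\ell)/V$ in $\T$. The result is the
unique stable submodule which has stable quotient and agrees with $V$ at
the new vertices. We obtain maps from $\X$ and $\X_0$ to the set of pairs
$(N_0,N_*)$ of stable modules with cores $C$ and $C_i$. Stability is
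closed under extensions, so the fibres are $\Ext^1(N_0,N_*)$ and
$\Ext^1(N_*,N_0)$, respectively. Rescaling $\ell$ rescales the extension
classes.

There are no nonzero maps between $N_0$ and $N_*$. By \eqref{eq:euler}
for the enlarged quiver, the generating series of
$(\X\setminus\X_0)/\kk^\times$ is therefore the bracket on the left. The
generating series of $\X_0$ is $\CC_\ts(C)\CC_\ts(C_i)$.

Now sort $\X\setminus\X_0$ by cores. Up to scaling, these are the elements
of $\mathcal C_i(C)$ and the pairs $(C,\bar\ell)$, where $\bar\ell$ is a
nonzero functional on the space of $C$ at $i$. Since $C$ has no nonzero
submodule in $\A$, such a functional is given by a combination of paths
from $i$ to the vertices of the original framing. This combination
defines a functional $\ell_N$ on every $N$, which kills its submodules in
$\A$. The map $(N,\ell)\mapsto(N,\ell+\ell_N)$ identifies $\X_0$ with the
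stable modules of core $(C,\bar\ell)$. These cores form a projective
space of Euler characteristic $c_i$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Since $\CC_\ts(C_i)/x_i$ is a series in $y$ with constant term $1$, the
map $\phi_\ts$ is an automorphism preserving each $x^{-\delta}\kk[[y]]$.
On that space, $\{-,t_j\}$ is multiplication by $\delta_jt_j$. The set
$\mathcal C_i(C_j)$ is empty, so Lemma~\ref{lem:multiplication} gives
$\{\phi_\ts x_j,\phi_\ts x_i\}=0$. Hence $\phi_\ts$ is Poisson.

Write
$\phi_\ts^{-1}\CC_\ts(C)-\CC(C)=x^{-\delta}\sum_e\Delta_e(C)y^e$.
We apply the lemma to both torsion pairs and subtract, obtaining
\[ (e_i-c_i)\Delta_e(C)=\int_{\mathcal C_i(C)}\Delta_e(C')\,d\chi. \]
Fix $e$ and use descending induction on $|c|$, for all framings at once.
If $e\not\geq c$, then $\Delta_e(C)=0$. The same holds for $e=c$, where
$C$ is the only module counted. Otherwise $e_i>c_i$ for some $i$. Each
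$C'$ is larger than $C$, so the integral vanishes by induction.
\end{proof}

\subsection{Extremal quotients}
Lift $d$ to a map between sums of summands of $\Gamma$, and let $L$ be its
cone. Then $\Hom^1(L,X)=\E(d,X)$. For a submodule $U\subseteq M$ of finite
codimension, form the triangle $L_U\to L\to M/U$ and put
$v_U=\delta+\dv(M/U)B$. For $X\in\A$, the groups $\Hom^j(L_U,X)$ vanish
outside $0\leq j\leq2$, and
\begin{equation}\label{eq:lift}
\begin{gathered}
\Hom(L_U,X)=\Hom(U,X),\qquad \Hom^2(L_U,X)=D\Hom(X,M/U),\\
v_U(X)=\hom(U,X)-\hom^1(L_U,X)+\hom(X,M/U).
\end{gathered}
\end{equation}
For $R\in\A$ we always use its minimal presentation. Its weight and
\emph{coweight} are
\[ \delta_R(S_i)=\hom(R,S_i)-\ext^1(R,S_i),\qquad
\check\delta_R=\delta_R+(\dv R)B. \]

Call $\theta$ \emph{admissible} for $M$ if, below any given value of
$\theta$, there are only finitely many dimension vectors of quotients of
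$M$. The submodules $U$ minimizing $\theta(M/U)$ are then closed under sum
and intersection. Let $U^-\subseteq U^+$ be the smallest and the largest,
and write
\[ K=U^+/U^-,\qquad L^\pm=L_{U^\pm},\qquad v^\pm=v_{U^\pm}. \]
The module $M/U^\pm$ is torsion-free for $\theta^\pm$, and the
finite-dimensional quotients of $U^\pm$ are torsion. Also $K$ belongs to
the abelian category $\W_\theta$ of \emph{semistable} modules: those $X$
with $\theta(X)=0$ and $\theta\leq0$ on submodules. For $X\in\W_\theta$,
formula \eqref{eq:lift} gives
\begin{equation}\label{eq:semistable}
\Hom(L^-,X)=\Hom^2(L^+,X)=0,\qquad
v^+(X)=\hom(K,X)-\hom^1(L^+,X).
\end{equation}
The triangle $L^-\to L^+\xrightarrow{p}K$ then shows that
$p^*:\Ext^1(K,X)\to\Hom^1(L^+,X)$ is injective.

\subsection{Walls}
We call $\theta$ a \emph{wall} with normal $\gamma$ if
$\theta^\perp\cap\NN^n=\NN\gamma$, where $\gamma$ is primitive. Then
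$v^+(\gamma)=v^-(\gamma)$. The wall is \emph{finite} if $v^+(\gamma)>0$ for
some module in $\A$.

\begin{lemma}\label{lem:wall}
For every wall there is a series $w$ in $y^\gamma$, with constant term
$1$, such that
\[ \phi_{\theta^+}\phi_{\theta^-}^{-1}(x^{-g}t^e)=x^{-g}t^e\,w^{-g(\gamma)}. \]
If the wall is finite, then $\W_\theta$ has finitely many simple objects
and $w$ is a polynomial in $y^\gamma$. In that case every presentation for
which $\theta$ is admissible satisfies
\begin{equation}\label{eq:edge}
\dv K\geq v^+(\gamma)(\deg w)\,\gamma,
\end{equation}
with equality if $\Hom^1(L^+,-)$ vanishes on $\W_\theta$.
\end{lemma}

\begin{proof}
For a submonoid $P\subseteq\NN^n$, consider the automorphisms which fix
$t$ and multiply each $x_i$ by a series $1+\sum_{0\ne e\in P}a_ey^e$.
They form a group $G(P)$. By definition $\phi_\ts\in G(\dv\T)$. Let
$\phi_\infty$ correspond to $\T=\A$. Theorem~\ref{thm:transport}, applied
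to the presentations $0\to P_i$, gives
$\phi_\ts\phi_\infty^{-1}\in G(\dv\F)$. Hence
$\phi_{\theta^+}\phi_{\theta^-}^{-1}$ lies in
$G(\theta\geq0)\cap G(\theta\leq0)$, and it sends $x_i$ to
$x_iw_i(y^\gamma)$. These elements Poisson-commute, which means that
$\gamma_j\log w_i=\gamma_i\log w_j$. Thus $w_i=w^{\gamma_i}$.

As $\phi_{\theta^-}\in G(\theta>0)$, the series $w_i$ is the part of
$\CC_{\theta^+}(C_i)/x_i$ with $\theta(e)=0$. It counts the objects
$X\in\W_\theta$ with a functional on $X_i$ which kills no nonzero
subobject.

Suppose that some module has $v^+(\gamma)>0$. By \eqref{eq:semistable},
every simple object $S$ of $\W_\theta$ is a quotient of its subquotient
$K$. If $X$ has socle $S$, then $v^+(X)\leq\hom(K,X)\leq[K:S]$. So $X$ has
bounded length, and $S$ has an injective envelope in $\W_\theta$. The
exact functor $X\mapsto DX_i$ is therefore represented by an object
$I^{(i)}\in\W_\theta$, and $w_i$ counts its subobjects. Thus every
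$w^{\gamma_i}$ is a polynomial. Since $\gamma$ is primitive, so is $w$,
and $\dv I^{(i)}=\gamma_i(\deg w)\gamma$. Taking $X=I^{(i)}$ in
\eqref{eq:semistable} proves the last assertion.
\end{proof}

\section{Supports of characters and theta functions}\label{sec:bounds}

Fix $R\in\A$ and put
\[ \Lambda_\ts(x^{-g}t^e)=\check\delta_R(e)+g(\ts R). \]
With $v=\delta_R+\dv(R/\ts R)B$, this reads
$\Lambda_\ts(x^{-\delta}y^e)=\delta(\ts R)+v(e)$. For $u\in\mathbb L$, let
$\deg_Ru$ be the supremum of $\Lambda_\ts(m)$ over all torsion pairs $\ts$
and all monomials $m$ of $\phi_\ts(u)$. Multiplication by $t^e$ adds
$\check\delta_R(e)$ to this degree.

\begin{theorem}[Support bounds]\label{thm:bounds}
\textup{(a)} If $x^{-g}t^e$ is a monomial of $u$ with $|e|$ minimal, then
\[ \check\delta_R(e)+f_R(g)\leq\deg_Ru. \]
\textup{(b)} Every presentation satisfies $\deg_R\CC(d)\leq\hom(M,R)$.

\noindent\textup{(c)} For every $g\in\ZZ^n$ there is a series
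$\vartheta_g=x^{-g}(1+\sum_{e\ne0}a_ey^e)$ with
$\deg_R\vartheta_g\leq f_R(g)$.
\end{theorem}

The monomial in (a) occurs in every $\phi_\ts(u)$, and $g(\ts R)=f_R(g)$
for $\ts=g^+$. This proves (a).

\begin{proof}[Proof of \textup{(b)}]
Put $T=\ts R$ and $F=R/T$. By Theorem~\ref{thm:transport}, we must show
that $\delta(T)+v(N)\leq\hom(M,R)$ for every stable $N$ with core $S_0$.
Enlarge $N'$ by the largest submodule of $N/N'$ which lies in $\T$ and
comes from a submodule of $N$ in $\A$. This gives a filtration of $N$ with
factors $Y\in\F$, $S_0$ and $Z\in\T$, from the bottom up. Its lower two
steps have no nonzero quotient in $\F$, and $N/Y$ has no nonzero submodule
in $\T$.

Let $a\in\Ext^1(S_0,Y)$ and $b\in\Ext^1(Z,S_0)$ be the extension classes.
Then $ab=0$, and the maps
\[ \Hom(Y,F)\to\Ext^1(S_0,F),\ \alpha\mapsto\alpha a,\qquad
\Hom(T,Z)\to\Ext^1(T,S_0),\ \beta\mapsto b\beta \]
are injective. The class $\xi\in\Ext^1(F,T)$ of $R$ and the Calabi--Yau
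trace of the framed Ginzburg algebra define a pairing of the two targets.
The two images are orthogonal, because
$\op{tr}(b\beta\xi\alpha a)=\pm\op{tr}(\beta\xi\alpha ab)=0$. The rank $r$
of the pairing is the rank of the connecting map
$\Hom^1(S_0,F)\to\Hom^2(S_0,T)$. Applying \eqref{eq:lift} to $R$, we get
\[ v(N)\leq\hom(Y,F)+\hom(T,Z)\leq\ext^1(S_0,F)+\ext^1(T,S_0)-r. \]
By \eqref{eq:euler}, $\ext^1(T,S_0)=\ext^1(S_0,T)-\delta(T)$. The long exact
sequence now identifies the right side with
$\ext^1(S_0,R)-\delta(T)=\hom(M,R)-\delta(T)$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Let $m=x^{-g'}t^e$. Its coefficient in $\phi_\ts(u)$, and the submodule
$\ts R$, depend only on a chamber of the arrangement of hyperplanes
$a^\perp$ with $0<a\leq e+\dv R$. Adjacent chambers are represented by
$\theta^\pm$ for a wall $\theta$. By Lemma~\ref{lem:wall}, the coefficient
is the same in all chambers whose closure contains $g'$. Denote it by
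$c_m(u)$. It is the coefficient of $m$ in $u$, plus a combination of
coefficients of lower order in $t$. Hence there is a unique series
$\vartheta_g$ of the stated form with $c_m(\vartheta_g)=0$ for all
$m\ne x^{-g}$.

Suppose that $m$ occurs in $\phi_\ts(\vartheta_g)$. We show that
$\Lambda_\ts(m)\leq f_R(g)$ by induction on $|e|$. This is clear for $e=0$.
Otherwise start at a general point of the chamber of $\ts$ and move in
the direction $g'$. At a wall with normal $\gamma$, put $k=|g'(\gamma)|$,
and let $r\gamma$ be the dimension vector of the subquotient $K$ of $R$.
Crossing the wall increases $\Lambda(m)$ by $kr\geq0$.

Since $c_m(\vartheta_g)=0$, the monomial disappears at some first
crossing, say from $\ts_1$ to $\ts_2$. By Lemma~\ref{lem:wall}, we have
$m=m'y^{j\gamma}$ with $j\geq1$, where $m'$ occurs in
$\phi_{\ts_2}(\vartheta_g)$ and $y^{j\gamma}$ occurs in $w^k$. Hence
\[ \Lambda_\ts(m)\leq\Lambda_{\ts_1}(m)
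=\Lambda_{\ts_2}(m')-kr+j\,v^+(\gamma), \]
with $v^+$ computed for $R$. If $v^+(\gamma)>0$, the wall is finite, so
$j\leq k\deg w$, and $jv^+(\gamma)\leq kr$ by \eqref{eq:edge}. The last
inequality is trivial if $v^+(\gamma)\leq0$. We conclude by applying the
induction hypothesis to $m'$.
\end{proof}

\section{Extremal quotients of general presentations}\label{sec:general}

A \emph{general presentation} of weight $g$ is a map
$P([-g]_+)\to P([g]_+)$ whose truncations, modulo the powers of the arrow
ideal, avoid countably many proper closed subsets. We write $M_g$ for its
cokernel, $X_g$ for its character, and $\hom(g,R)=\hom(M_g,R)$. Quotients
of bounded dimension depend on only one truncation, so we may work over
a finite-dimensional space of presentations.

\begin{proposition}\label{prop:general}
Let $\theta$ be admissible for $M_g$ and $M_{\tilde g}$.

\noindent\textup{(a)} If $\theta$ is a finite wall, then $M_g$ satisfies
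$\dv K=[v^+(\gamma)]_+(\deg w)\gamma$.

\noindent\textup{(b)} If $M_g$ and $M_{\tilde g}$ have the same vector
$v^+$, then $g=\tilde g$.
\end{proposition}

Part (b) plays the role which valuative independence \cite{CMMM} plays for
theta functions.

\subsection{Deformations}
The quotients $F=M/U^+$ and $G=M/U^-$ are the only ones with their
dimension vectors. By generic smoothness they vary in flat families near
a general presentation, and so does $K$. A tangent vector $\dot d$ thus
has \emph{Kodaira--Spencer classes} $\xi_F$, $\xi_G$, $\xi_K$, which are
self-extensions of these modules.

Call $R\in\A$ \emph{rigid} if $\hom(R,R)=\delta_R(R)$. This says that
$\E(d,R)=0$ for its minimal presentation $d$, that is, $R$ is
$\tau$-rigid.

\begin{lemma}\label{lem:deformation}
For a general presentation, every element of $\Hom^1(L^+,K)$ equals
$\xi_Kp$ for some $\dot d$. For a rigid module, $\Hom^1(L^+,K)=0$.
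\end{lemma}

\begin{proof}
Write $L^+\xrightarrow{\iota}L\xrightarrow{\pi_F}F\xrightarrow{\partial}L^+[1]$
for the defining triangle. Let $\pi_G:L\to G$ and $j:K\to G$ be the
natural maps, so that $\pi_G\iota=jp$.

In the rigid case $\Hom^1(L,F)=\Hom^1(L,G)=0$. In the general case, let
$q:P(\beta_0)\to G$ be the quotient map. Differentiating $qd=0$ gives
$\xi_G\pi_G=\pm[q\dot d]$ in $\E(d,G)$. Since $q$ is onto, every element of
$\Hom^1(L,G)$ has the form $\xi_G\pi_G$, and similarly for $F$. In both
cases,
\begin{equation}\label{eq:restrict}
\zeta\iota=0\qquad\text{for all }\zeta\in\Hom^1(L,F).
\end{equation}

We have $\Hom^2(L,L^-)=0$ since $L^-$ has no positive cohomology, and
$\Hom^3(F,L^-)=D\Hom(U^-,F)=0$. Hence $\Hom^2(L^+,L^-)=0$. So any
$\eta\in\Hom^1(L^+,K)$ can be written as $p\xi$ with
$\xi\in\Hom^1(L^+,L^+)$. By \eqref{eq:restrict}, the class
$\iota\xi\partial\in\Hom^2(F,L)$ pairs to zero with the dual space
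$\Hom^1(L,F)$, and thus vanishes. Therefore $\iota\xi=\xi_0\iota$ for some
$\xi_0\in\Hom^1(L,L)$, and $j\eta=(\pi_G\xi_0)\iota$.

This is zero in the rigid case. In the general case it equals
$\xi_G\pi_G\iota=j\xi_Kp$ for some $\dot d$. Composition with $j$ is
injective because $\Hom(L^+,F)=0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}\textup{(a)}]
If $K=0$, use \eqref{eq:edge}. Otherwise let $q:K\to S$ be a simple
quotient in $\W_\theta$. There are only finitely many $S$, so $\hom(K,S)$
is constant near a general presentation. Hence $q$ deforms along every
$\dot d$, which means that $q\xi_K=0$. The map
$q_*:\Hom^1(L^+,K)\to\Hom^1(L^+,S)$ is onto by \eqref{eq:semistable} and
zero by Lemma~\ref{lem:deformation}. So $\Hom^1(L^+,S)=0$, and
$v^+(S)=\hom(K,S)>0$.

It follows that $v^+(\gamma)>0$, so every simple object is a quotient of
$K$. Thus $\Hom^1(L^+,-)$ vanishes on $\W_\theta$, and \eqref{eq:edge} is
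an equality.
\end{proof}

\subsection{A Chern class comparison}
We mark the objects attached to $M_{\tilde g}$ with a tilde.

\begin{lemma}\label{lem:chern}
If $v^-=\tilde v^-$, then $\dv K=\dv\tilde K$, and hence $v^+=\tilde v^+$.
\end{lemma}

\begin{proof}
Put $e=\dv K$. By symmetry it suffices to prove $e\leq\dv\tilde K$. Since
$p^*$ is injective, Lemma~\ref{lem:deformation} shows that
$\Ext^1(K,K)\simeq\Hom^1(L^+,K)$ and that every self-extension of $K$ is a
Kodaira--Spencer class. The space of presentations is smooth. Hence the
scheme of representations of dimension $e$ is smooth at $K$, of dimension
\[ \dim\op{GL}(e)+\ext^1(K,K)-\hom(K,K)=\dim\op{GL}(e)-v^-(e). \]
Here we used \eqref{eq:semistable} and $v^+(e)=v^-(e)$.

By \eqref{eq:lift}, the perfect complex $L^-\otimes^{\mathbf L}_\Gamma J$ is
represented by $P(a)\to P(b)\to P(c)$ in degrees $-2,-1,0$, with
$a-b+c=v^-$. After adding contractible summands, we may assume that
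$a=\tilde a$. Write $X^a=\Hom(P(a),X)$. For $X\in\W_\theta$, the first map
of $X^c\to X^b\to X^a$ is injective, and the second has cokernel
$D\Hom(X,K)$.

Let $Y$ be the moduli space of pairs $(X,\ell)$, where $X\in\W_\theta$ has
dimension vector $e$ and $\ell\in DX^a$ kills no nonzero subobject. It is a
projective fine moduli space \cite{Kin94}. Indeed, we may replace $\theta$
by an integral weight with the same signs on the vectors below $e$. The
pairs are then the stable modules of a finite-dimensional framed algebra,
for the generic weight which is $k\theta+(1,\ldots,1)$ on $Q$, with
$k\gg0$, and $-|e|$ at the sink.

Let $\X$ be the tautological module on $Y$. The functional $\ell$ gives a
section of the vector bundle $\mathcal K=(\X^b/\X^c)^*$, which has rank
$a(e)-v^-(e)$. Its zeros are the subobjects of $K$ of dimension $e$, so
there is exactly one. At this point $Y$ has dimension $a(e)-v^-(e)$, by the
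first paragraph. Thus the top Chern class of $\mathcal K$ has positive
degree on a component of $Y$ \cite[Proposition~14.1]{Ful98}.

The bundle $\tilde{\mathcal K}$ has the same class
$\sum_i(a_i-v^-_i)[\X_i^*]$ in $K^0(Y)$. So its section also has a zero,
which is a subobject of $\tilde K$ of dimension $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}\textup{(b)}]
We induct on $\dim F+\dim\tilde F$. If it is zero, then
$g=v^+=\tilde v^+=\tilde g$. Otherwise consider the admissible weights
$\theta+s(1,\ldots,1)$. For small $s>0$, the quotients $F$ and $\tilde F$
are the unique minimizers. At the first $s$ where this fails, they are
the largest minimizing quotients, so $v^-=\tilde v^-$ there.
Lemma~\ref{lem:chern} gives $v^+=\tilde v^+$ at this weight, where the
smallest minimizing quotients have smaller total dimension.
\end{proof}

\section{Saturation at rigid modules}\label{sec:saturation}

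\begin{theorem}[Saturation]\label{thm:saturation}
For every quiver with potential, every rigid $R\in\A$, and every
$g\in\ZZ^n$,
\[ \hom(g,R)=f_R(g). \]
\end{theorem}

The inequality $\geq$ holds because $\hom(M_g,U)\geq g(U)$. Let $\U$ be the
set of weights at which it is strict. We induct on $\dim R$, for all
quivers with potential at once. After restricting to its support, we may
assume that $R$ is sincere. We first show that $\U$ is finite, and then
that it is empty.

\subsection{Reduction to semistable modules}
The following description by Ext-quivers is standard; compare
\cite[Section~8]{KS08}.

\begin{lemma}\label{lem:local}
The extension closure of finitely many simple objects $T_j$ of
$\W_\theta$ is equivalent to the category $\A'$ of another quiver with
potential.
\end{lemma}

\begin{proof}
Choose cocycles $\xi_\alpha$ giving bases of the spaces
$\Ext^1_{\kk Q}(T_j,T_l)$, and take them as the arrows of $Q'$. For a
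nilpotent representation $V$ of $Q'$, put $\Phi V=\bigoplus_jT_j\otimes V_j$,
where an arrow $a$ acts by
$a\otimes1+\sum_\alpha\xi_{\alpha,a}\otimes V_\alpha$. This exact functor
between hereditary categories is bijective on $\Hom$ and $\Ext^1$ for
simple objects, and hence for all objects. So it is an equivalence onto
the extension closure of the $T_j$ among representations of $Q$.

Substitute these operators in $W$ and take traces over the $T_j$. As the
$T_j$ are nilpotent, we obtain a formal potential $W'$ with
$\op{tr}_VW'=\op{tr}_{\Phi V}W$, also over the dual numbers. A
representation satisfies the Jacobian relations exactly when the
derivative of this trace vanishes on its self-extensions. Hence $\Phi$
matches the modules over the two Jacobian algebras. Taking $V$ simple
shows that $W'$ has no linear terms.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $\U$ is finite.
\end{lemma}

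\begin{proof}
We begin with an incidence construction, valid for a module $X$ over any
finite-dimensional algebra. Let $H=\Hom(P^1,P^0)$ have weight $g$, and let
$\G$ be a smooth irreducible locally closed subvariety of the Grassmannian
$\Gr_eX$ of submodules. Consider the pairs $(d,q)$ with $d\in H$ and
$q:P^0\to X$, such that $qd=0$ and $I=\op{im}q\in\G$. They form a vector
bundle over an open subset of a vector bundle over $\G$, of total dimension
$\dim H+g(e)+\dim\G$. Differentiating $qd=0$ shows that the projection to
$H$ is submersive at $(d,q)$ if and only if
\begin{equation}\label{eq:submersive}
T_I\G\subseteq\Hom(I,X/I)\longrightarrow\Hom(\op{coker}d,X/I)
\longrightarrow\E(d,I)\quad\text{is onto}.
\end{equation}
So the general value of $\hom(\op{coker}d,X)$ is the maximum of
$g(e)+\dim\G$ over those $\G$ for which \eqref{eq:submersive} holds
somewhere.

Suppose that $\U$ is infinite, and choose distinct $g_k\in\U$ whose
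directions converge to some $\theta\ne0$. Take $X=R$, over a large
truncation of $J$. On a subsequence, the maximum is attained at a fixed
$e$. Then $g_k(e)\geq f_R(g_k)-\dim\Gr_eR$, so $\theta(e)=f_R(\theta)$. Fix
one $g=g_k$ and a maximizing $\G$, and form $U^\pm$ and $K$ for $R$ and
$\theta$. Every $I\in\G$ satisfies $U^-\subseteq I\subseteq U^+$ and
$I/U^-\in\W_\theta$. Since $\E(d,-)$ is right exact, \eqref{eq:submersive}
remains true for the family of submodules $I/U^-$ of $K$.

Apply Lemma~\ref{lem:local} to the simple factors of $K$ in $\W_\theta$.
The objects of $\A'$ of Loewy length at most that of $K$ are the modules
over a finite-dimensional algebra, namely the endomorphism algebra of the
functor taking the vector space underlying a $J$-module. This algebra
receives a homomorphism from $J$. Extending scalars in $d$ changes none of
the spaces in \eqref{eq:submersive}. Thus, if $g'$ is the restriction of
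$g$ to the Grothendieck group of $\A'$,
\[ \hom_{\A'}(g',K)\geq g(e)-g(U^-)+\dim\G=\hom(g,R)-g(U^-). \]

Let $\delta'$ be the weight of $K$ in $\A'$. Injectivity of $p^*$ and
\eqref{eq:semistable} give $v^+(S)\leq\delta'(S)$ for the simple objects
$S$ of $\A'$. By Lemma~\ref{lem:deformation},
\[ \hom(K,K)=v^+(K)\leq\delta'(K)\leq\hom(K,K), \]
so $K$ is rigid in $\A'$. Its length there is less than $\dim R$, because
$R$ is sincere and $\theta\ne0$. By induction,
$\hom_{\A'}(g',K)=g(U/U^-)$ for some submodule $U\subseteq R$. Hence
$\hom(g,R)\leq g(U)$, contrary to $g\in\U$.
\end{proof}

\subsection{The transition determinant}
Put $h=\check\delta_R$. We apply \eqref{eq:lift} to the zero submodule of
$R$. It gives $\hom(X,R)-h(X)=\hom^1(L_0,X)$, and the functor
$\Hom^1(L_0,-)$ is left exact. Since $h(R)=\delta_R(R)$, this functor
vanishes on $R$, and hence on all submodules of powers of $R$.
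Consequently every finite-dimensional quotient $G$ of $M_g$ satisfies
\begin{equation}\label{eq:quotient}
h(G)\leq\hom(g,R),
\end{equation}
with equality for the image of the universal map from $M_g$ to a power of
$R$. In particular, all weights
\begin{equation}\label{eq:theta}
\theta=\rho-sh,\qquad \rho\in\RR^n_{>0},\quad s\geq0,
\end{equation}
are admissible for all $M_g$. We give $x^{-g}t^e$ the \emph{level}
$\theta(e)$.

Assume that $\U\ne\emptyset$. The series $\vartheta_{g'}$ for $g'\in\U$, and
$X_{g'}$ for $g'\notin\U$, have $\deg_R\leq f_R(g')$. We subtract lowest
terms successively and use Theorem~\ref{thm:bounds}. For $g\in\U$ this
gives a $t$-adic expansion
\[ X_g=\sum_{g'\in\U}A_{gg'}\vartheta_{g'}+\sum_{g'\notin\U}A_{gg'}X_{g'},
\qquad A_{gg'}\in\kk[[t]], \]
in which each $t^e$ occurring in $A_{gg'}$ satisfies $g'=g+eB$ and
$h(e)+f_R(g')\leq\hom(g,R)$.

The finite matrix $A=(A_{gg'})_{g,g'\in\U}$ is the identity modulo $t$. Put
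$\Delta=\det A$. The exponents of $\Delta$ satisfy $eB=0$, and $h$ is
bounded above on them. Multiplying by the adjugate of $A$, we obtain, for
each $g\in\U$,
\begin{equation}\label{eq:inverse}
\vartheta_g=\sum_eb_e\,t^eX_{g+eB},\qquad
\sum_eb_et^e=\Delta^{-1}\sum_ea_et^e,\qquad b_0=1,
\end{equation}
where, for some constant $c$,
\begin{equation}\label{eq:control}
h(e)+\hom(g+eB,R)\leq c\qquad\text{if }a_e\ne0.
\end{equation}
The coefficients of the $X_{g'}$ with $g'\in\U$ in \eqref{eq:inverse} form
the matrix $A^{-1}$.

For $\theta$ as in \eqref{eq:theta}, put $q(e)=\dv(M_{g+eB}/U^+)$. The
lowest level in $t^eX_{g+eB}$ is $\lambda(e)=\theta(e+q(e))$, and
$x^{-g}y^{e+q(e)}$ has coefficient $1$ there. By \eqref{eq:quotient},
\begin{equation}\label{eq:level}
\lambda(e)\geq\rho(e)-s\bigl(h(e)+\hom(g+eB,R)\bigr).
\end{equation}
Proposition~\ref{prop:general}(b) shows that
\begin{equation}\label{eq:distinct}
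(e+q(e))B=(e'+q(e'))B\quad\Longrightarrow\quad eB=e'B\text{ and }q(e)=q(e').
\end{equation}

\begin{lemma}\label{lem:determinant}
Every exponent $e$ of $\Delta$ satisfies $h(e)\leq0$.
\end{lemma}

\begin{proof}
Suppose not. Choose $\rho$ with coordinates linearly independent over
$\QQ$. Let $s$ be the minimum of $\rho(e)/h(e)$ over the exponents with
$h(e)>0$; it exists since $h$ is bounded. Then $\theta\geq0$ on all
exponents of $\Delta$. By the choice of $\rho$, we have
$\theta^\perp\cap\ZZ^n=\ZZ\gamma$, where $\gamma\in\NN^n$, $\gamma B=0$ and
$h(\gamma)>0$. The level zero part $\Delta_0$ of $\Delta$ is a nonconstant
polynomial in $t^\gamma=y^\gamma$. The wall $\theta$ is finite, because $R$
has $v^+(\gamma)=h(\gamma)$.

Fix $g\in\U$ and put $k=[g(\gamma)]_+$. Let $u\in x^{-g}\kk[[y]]$ be nonzero
with $\deg_Ru<\infty$. Its part of lowest level is a monomial times a
series $\pi(t^\gamma)$. The map $\phi_{\theta^-}$ leaves this part
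unchanged, and $\phi_{\theta^+}$ multiplies it by $w^{-g(\gamma)}$. Both
results are finite sums, since $\Lambda_\ts(t^\gamma)=h(\gamma)>0$. Hence
\begin{equation}\label{eq:divisible}
\pi/w^k\text{ is a polynomial.}
\end{equation}
For $u=t^eX_{g+eB}$, normalized by $\pi(0)=1$,
Proposition~\ref{prop:general}(a) gives $\deg\pi\leq k\deg w$. So $\pi=w^k$
in that case.

Write $\Delta^{-1}=\Delta_0^{-1}\sum_j(1-\Delta/\Delta_0)^j$. By
\eqref{eq:control} and \eqref{eq:level}, the $e$ with $b_e\ne0$ and
$\lambda(e)$ below a given value lie on finitely many lines $e+\ZZ\gamma$.
The function $\lambda$ is constant on each line. By \eqref{eq:distinct}, it
takes different values on different lines.

We claim that each line contains only finitely many such $e$. Otherwise
take the lowest line with infinitely many, and subtract from $\vartheta_g$
the finitely many terms of \eqref{eq:inverse} below it. The difference has
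finite $\deg_R$. Its series $\pi$ is $w^k$ times an infinite series, which
contradicts \eqref{eq:divisible}.

Thus every entry of $A^{-1}$ has finitely many terms below each level. The
same is then true of its determinant $\Delta^{-1}$. But the level zero part
of $\Delta^{-1}$ is the infinite series $\Delta_0^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saturation}]
Suppose that $g\in\U$. By Lemma~\ref{lem:determinant}, the bound
\eqref{eq:control} also holds whenever $b_e\ne0$. Choose $\theta$ in
\eqref{eq:theta} with coordinates linearly independent over $\QQ$. By
\eqref{eq:level} and \eqref{eq:distinct}, the function $\lambda$ attains
its minimum on $\{e:b_e\ne0\}$ at a single point. The corresponding
monomial cannot cancel in \eqref{eq:inverse}. So $\vartheta_g$ has a
monomial of level at most $\lambda(0)$.

Theorem~\ref{thm:bounds}(c), for $\T=0$, gives $h(e)\leq f_R(g)$ on the
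exponents of $\vartheta_g$. If $G$ attains equality in \eqref{eq:quotient},
we obtain
\[ -s\,f_R(g)\leq\lambda(0)\leq\theta(G)=\rho(G)-s\hom(g,R). \]
Take $s=1$ and let $\rho$ tend to zero. Then $\hom(g,R)\leq f_R(g)$, a
contradiction.
\end{proof}

\section{Generic bases}\label{sec:basis}

We now assume that $J$ is finite-dimensional. Characters are
multiplicative on direct sums, so their $\ZZ[t]$-span $\mathscr A_J$ is an
algebra. It is the Caldero--Chapoton algebra with principal coefficients.

\begin{theorem}[Generic basis]\label{thm:basis}
We have $\dv(g)=(f_{I_1}(g),\ldots,f_{I_n}(g))$ for all $g\in\ZZ^n$. Every
presentation $d$, of weight $\delta$ and with cokernel $M$, satisfies
\[ \CC(d)=\sum_{e\in\NN^n}c_e\,t^eX_{\delta+eB},\qquad c_e\in\ZZ,\quad c_0=1, \]
where $c_e=0$ unless $e+\dv(\delta+eB)\leq\dv M$. The $X_g$ form a
$\ZZ[t]$-basis of $\mathscr A_J$.
\end{theorem}

\begin{proof}
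The injective $I_i$ is rigid, and its coweight is the $i$th coordinate
vector. The first assertion is therefore Theorem~\ref{thm:saturation}.

Consider the integral series $u\in x^{-\delta}\ZZ[[y]]$ with
$\deg_{I_i}u\leq\dim M_i$ for all $i$. By Theorem~\ref{thm:bounds}(b),
$\CC(d)$ is one of them. If $x^{-\delta}y^e$ occurs in such a series with
$|e|$ minimal, then $e+\dv(\delta+eB)\leq\dv M$, by
Theorem~\ref{thm:bounds}(a) and the first assertion. So $t^eX_{\delta+eB}$
obeys the same degree bounds, and we may subtract a multiple of it to
remove that monomial. The process stops because $e\leq\dv M$. Finally,
$X_g\equiv x^{-g}$ modulo $t$, which gives linear independence.
\end{proof}

\subsection{Other coefficients}
At $t=1$, the character $\CC(d)$ is the Caldero--Chapoton function of
\cite{CLS15}, where the summands $P_i\to0$ give the decoration. The $X_g$
become the generic functions of \cite{CLS15}, since general projective and
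general injective presentations describe the same components
\cite{Pla13}, \cite[Theorem~3.11]{FeiR}.

For geometric coefficients \cite{GLaS}, one substitutes Laurent monomials
in the frozen variables for the $t_i$, and multiplies each character by
such a monomial. The ground ring is the Laurent polynomial ring in the
frozen variables. The exponents of the specialized $y_i$ are, up to sign,
the rows of the extended exchange matrix $\widetilde B$.

\begin{corollary}\label{cor:coefficients}
For all geometric coefficients, including trivial ones, the generic
characters span the Caldero--Chapoton algebra. They form a basis in each
of the following cases.

\noindent\textup{(a)} No nonzero $e\in\NN^n$ satisfies $e\widetilde B=0$.
This holds if $\widetilde B$ has full rank.

\noindent\textup{(b)} All the numbers $\chi(\Gr^eP_i)$ are nonnegative.
\end{corollary}

\begin{proof}
Spanning follows by specializing Theorem~\ref{thm:basis}. In case (a),
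some linear form is positive on the exponents of all $y_i$. The products
of the $X_g$ with frozen monomials then have distinct lowest terms, as in
\cite[Proposition~4.3]{CLS15}.

For (b), it is enough to prove independence at $t=1$. Put
$\theta(e)=\omega(eB)$, where $\omega$ has coordinates linearly independent
over $\QQ$. The part of $X_g$ of lowest level is $x^{-v^+}t^{\dv F}\pi_g$,
where $\pi_g\in\ZZ[t]$ has constant term $1$ and top exponent $\dv K$. The
vectors $v^+$ are distinct by Proposition~\ref{prop:general}(b). So we
need only show that $\pi_g(1)\ne0$.

Fix $g$ and a large $k$, and consider the hyperplanes $\gamma^\perp$ with
$\gamma\in\NN^n$ primitive and $|\gamma|\leq k$. Pass from the chamber of
$\theta^-$ to that of $\theta^+$ along a general perturbation of the
segment $\theta+\varepsilon(g+s(1,\ldots,1))$. It crosses exactly the
hyperplanes with $\gamma B=0$, once each, beginning with those where
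$g(\gamma)>0$. These walls are finite, as we see from $R=\bigoplus_iI_i$.
Let $w_\gamma$ be their polynomials.

Modulo terms of order greater than $k$, the first group of crossings
divides the part of lowest level by
$\prod_\gamma w_\gamma^{[g(\gamma)]_+}$. This product has top exponent
$\dv K$, by Proposition~\ref{prop:general}(a). By
Theorem~\ref{thm:bounds}(b) for the same $R$, the result has $t$-degree
bounded independently of $k$. For large $k$ the division is thus exact,
and so $\pi_g=\prod_\gamma w_\gamma^{[g(\gamma)]_+}$. The same argument
along the whole segment shows that $w_\gamma^{\gamma_i}$ divides the
polynomial $\pi$ of $0\to P_i$. That polynomial is positive at $1$ by
hypothesis. Hence every $w_\gamma(1)$ is nonzero.
\end{proof}

\begin{corollary}
The $\ZZ[t]$-algebra $\mathscr A_J$ is finitely generated.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:basis}, the map $g\mapsto\dv(g)$ is linear on the cones
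of a finite rational fan. Choose finitely many generators for the lattice
points of each cone. If $g$ is a sum of generators of one cone, the
product of their generic characters is $X_g$ plus terms $t^eX_{g'}$ with
$|\dv(g')|<|\dv(g)|$. Now induct on $|\dv(g)|$.
\end{proof}

\begin{example}[The Markov quiver]
Take the Markov quiver with the Jacobi-finite potential of
\cite[Example~4.3]{Pla13}. It has no reddening sequence, and
$(1,1,1)B=0$. The $F$-polynomials of its projectives are computed in
\cite[Section~2.5]{Fei26} and have nonnegative coefficients. By
Corollary~\ref{cor:coefficients}(b), the generic characters are a basis of
its Caldero--Chapoton algebra for all geometric coefficients, although
they do not all lie in the cluster algebra.
\end{example}

\end{document}
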